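\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\e}{\varepsilon}
\newcommand{\va}{\varphi}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bm}{\bar\mu}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemme}{Lemma}
\newtheorem{remarka}{Remark}
\newenvironment{proof}{\noindent{\bf Proof:} }{\hfill$\Box$\medskip}

\title{Finite time blow-up for two layers of density-dependent incompressible fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider two layers of incompressible fluid in dimension two, whose viscosity is a smooth positive function of the density. They are separated by a fixed flat interface, which is impermeable and transmits the tangential velocity and stress. For every non-constant viscosity law we find an open set of initial data, containing $C^\infty$ data, for which the strong solution blows up in finite time. There is no force and no vacuum. The velocity and the oscillation of the density in each layer can be arbitrarily small. The solution continues as a weak solution, whose density develops a jump inside each layer. The corresponding question for a single fluid is not settled here.
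\end{abstract}

\section{Introduction}
We study the equations of a viscous incompressible fluid with variable density,
\begin{equation}
\begin{cases}
\p_t\rho+u\cdot\n\rho=0,\\
\rho(\p_tu+u\cdot\n u)-\dv(2\mu(\rho)Du)+\n\Pi=0,\\
\dv u=0,\\
(\rho,u)_{/t=0}=(\rho_0,u_0),
\end{cases}
\label{NS}
\end{equation}
in dimension two. The strain $Du$ is the symmetric part of $\n u$, and the viscosity law $\mu$ is smooth and positive on $(0,\infty)$.

When $\mu$ is constant, planar solutions are globally regular \cite{LS}. For such fluids Haspot \cite{Ha} studied critical Besov velocities which need not be Lipschitz, at the price of a small loss of regularity on the density. He also pointed to variable viscosities and bifluid systems as applications. The theory with constant viscosity now reaches merely bounded densities \cite{HSWZ} and, for smoother densities, velocities in $VMO^{-1}$ \cite{HN}.

When $\mu$ is not constant, the question is whether the density can lose all its regularity. Lions \cite{Li} built global weak solutions and left their regularity open, even in dimension two. Strong solutions exist locally \cite{CK}. If $\mu(\rho_0)$ is close to a constant in $L^\infty$, the velocity satisfies global $W^{1,p}$ bounds with $p$ finite \cite{De,PW}, but these do not control $\n\rho$. The global regularity results \cite{AZ,GG,HW,LZ,PZ} all require a smallness condition which involves the regularity of the data, and the large data result \cite{YZZ} concerns a modified viscous term. The singularities known to us are of other kinds: they occur for inviscid fluids \cite{Eu}, or by self-contact of a free boundary \cite{CC}.

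We show here that a variable viscosity does create singularities in a bifluid system set in fixed smooth domains. Let $\T^2=(\R/2\pi\mathbb Z)^2$ and
$$\Omega_\pm=\{0<\pm x_2<\pi\},\qquad \Omega=\Omega_+\cup\Omega_-,\qquad \Sigma=\T^2\setminus\Omega.$$
We solve (\ref{NS}) in each layer, with
\begin{equation}
u_2=0,\qquad [u_1]=0,\qquad [\mu(\rho)\p_2u_1]=0\qquad\mbox{on }\Sigma,
\label{BC}
\end{equation}
where $[\cdot]$ is the jump across $\Sigma$. These are the classical conditions on an interface whose shape is held fixed by a strong surface tension (see \cite{Le}). The interface does no work, and the usual energy equality holds.

Spaces on $\Omega$ are understood layer by layer. We put $\dot u=\p_tu+u\cdot\n u$ and
$$H=\{\va\in H^1(\T^2)^2:\ \va_2=0\mbox{ on }\Sigma\},\qquad V=\{\va\in H:\ \dv\va=0\}.$$
Let $\mathcal D\subset W^{1,\infty}(\Omega)\times H^2(\Omega)^2$ be the set of data with $\inf\rho_0>0$ and $\dv u_0=0$ which satisfy (\ref{BC}). A solution is {\it strong} on $[0,T]$ if
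$$\rho\in L^\infty_T(W^{1,\infty}(\Omega)),\quad u\in L^\infty_T(H^2(\Omega))\cap L^2_T(W^{2,4}(\Omega)),\quad \p_tu\in L^\infty_T(L^2)\cap L^2_T(V).$$
We fix two reference densities $\rho_\pm>0$ such that, with $\mu_\pm=\mu(\rho_\pm)$,
\begin{equation}
\mu'(\rho_\pm)\neq0\qquad\mbox{and}\qquad 1<\frac{\mu_+}{\mu_-}<5+2\sqrt6.
\label{hyp}
\end{equation}
{\it Every non-constant law admits such densities}: take two close points of an interval where $\mu'\ne0$. We denote by $\bar\rho$ and $\bm$ the functions equal to $\rho_\pm$ and $\mu_\pm$ on $\Omega_\pm$.

\begin{theorem}\label{th1}
Assume (\ref{hyp}). Let $\alpha\in(0,\frac12]$, $\eta>0$ and $T>0$. There is an open set $\mathcal U\subset\mathcal D$, containing data which are $C^\infty$ on each closed layer, with the following properties. Each $(\rho_0,u_0)\in\mathcal U$ generates a unique maximal strong solution of (\ref{NS}), (\ref{BC}). Its lifespan satisfies $0<T^*\leq T$. Moreover
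$$\sup_{t<T^*}\big(\|\rho-\bar\rho\|_{L^\infty}+\|u\|_{W^{1,4}}+\|\dot u\|_{L^2}\big)\leq\eta,$$
whereas
$$\limsup_{t\to T^*}\|\rho(t)\|_{C^\alpha(\Omega)}=\infty\qquad\mbox{and}\qquad\int_0^{T^*}\|\n u\|_{L^\infty}\,dt=\infty.$$
\end{theorem}

The next theorem describes the singularity which forces this breakdown.

\begin{theorem}\label{th2}
Each of these solutions extends to a global weak solution with $\rho\in C(\R^+;L^2)$, $u\in L^\infty(\R^+;V\cap W^{1,4})$ and $\p_tu\in L^\infty(\R^+;L^2)$. There are a time $T_0\in[T^*,T]$ and a point of $\Sigma$ at which the restrictions of $\rho(T_0)$ to $\Omega_+$ and to $\Omega_-$ are both essentially discontinuous.
\end{theorem}

\begin{remarka}
The variation of the viscosity inside the layers is the cause of the blow-up. If $\mu(\rho)$ is replaced by $\bm$, then Lemma \ref{stokes} and Proposition \ref{hoff} below give $\n u\in L^2(\R^+;L^\infty)$ for small data, and strong solutions are global.
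\end{remarka}

\begin{remarka}
We do not solve the problem of Lions for a single fluid, on the torus or with no-slip walls. Our proof needs an interface which cannot bend but does transmit shear. We also do not exclude that a first singularity appears somewhere before the time $T_0$.
\end{remarka}

The mechanism is the following. Near a point of $\Sigma$ where the flow converges along the interface, the velocity is close to a hyperbolic linear flow. Because of the shear, its outgoing direction in each layer is oblique. This flow sharpens a density front and aligns it with that direction. The front and $\Sigma$ then enclose an acute wedge, which we fill with slightly less viscous fluid. Such a wedge amplifies the strain like $r^{-\gamma}$ at distance $r$ from its tip, down to the thickness $\ell$ of the front. Hence $\ell'\lesssim-\ell^{1-\gamma}$, and $\ell$ vanishes in finite time. The main difficulty is to keep the ratio of shear to compression, which fixes the angle of the wedge, under control through infinitely many scales. Assumption (\ref{hyp}) makes this ratio stable.

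Several ideas come from earlier work. A hyperbolic flow along a boundary was used by Kiselev and \v Sver\'ak \cite{KS}, and moving barriers by Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ}. A small homogeneity exponent is also central in Elgindi's blow-up \cite{El}. Stress singularities of bonded wedges are classical in elasticity \cite{Bo}. Our discrete dynamics for the linear part of $u$ combines Campanato's iteration with a point of view close to that of Maz'ya and McOwen \cite{MM}. The estimate on $\dot u$ follows Hoff \cite{Ho}; see \cite{PW} for rough viscosities.

Section \ref{s2} deals with the Stokes system with viscosity $\bm$. Section \ref{s3} contains the estimates for the momentum equation, and section \ref{s4} the collapse of the front. The theorems are proved in sections \ref{s5} and \ref{s6}. Local existence and uniqueness are established in an appendix.

\section{The Stokes system in two layers}\label{s2}
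Constants $c,C>0$ depend only on $\mu$ and $\rho_\pm$ (and on the function spaces involved), unless subscripts indicate more. We write $\|\cdot\|_p$ for the $L^p(\T^2)$ norm, $B_r$ for the disc of radius $r$ centered at $0$, $\theta$ for the polar angle, and
$$\n^\perp=(\p_2,-\p_1),\qquad |G|_r=\Big(r^{-2}\int_{B_r}|G|^4\Big)^{1/4}.$$

\subsection{Regularity}
\begin{lemme}\label{stokes}
Let $X$ be $L^p$ or $W^{1,p}(\Omega)$ with $2\le p<\infty$, or $C^\alpha(\Omega)$. If $v\in V$ and
\begin{equation}
\int2\bm Dv:D\va=\int F:\n\va\qquad\mbox{for all }\va\in V,
\label{base}
\end{equation}
then $\|\n v\|_X\le C\|F\|_X$. Let $r\le1$. If $h\in H^1(B_r)$ is divergence free, is tangent to $\Sigma$, and satisfies (\ref{base}) with $F=0$ for $\va$ supported in $B_r$, then
$$\|\n^2h\|_{L^\infty(B_{r/2}\cap\Omega)}\le Cr^{-1}|\n h|_r.$$
\end{lemme}
\begin{proof}
Let $S={\rm diag}(1,-1)$, $v^\sharp(x)=Sv(Sx)$ and $F^\sharp(x)=SF(Sx)S$. In $\Omega_+$ the field $v-v^\sharp$ vanishes on the boundary, and it solves the Stokes system with unit viscosity and source tensor $F/\mu_+-F^\sharp/\mu_-$. Testing with fields $\va=\va^\sharp$ shows that $\mu_+v+\mu_-v^\sharp$ solves the Stokes system in $\Omega_+$ with slip conditions and source tensor $F+F^\sharp$. The stated global and local estimates are classical for these two problems in a flat channel \cite{ADN,Ga,GM,SS}.
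\end{proof}

\subsection{The linear part of a velocity field}
For $A=(a,b)\in\R^2$ set
$$U_A(x)=\Big(-ax_1+\frac{2b}{\bm}x_2,\ ax_2\Big).$$
These fields solve the homogeneous problem near $0$. By the interface conditions, the first order Taylor expansion at $0$ of any $h$ as in Lemma \ref{stokes} is $h(0)+U_A$ for some $A$.

To measure $A$ at a given scale we use the dual solutions
$$W^j=\n^\perp\Psi^j=g_j(\theta)\frac{x}{|x|^2},\qquad \Psi^1=\frac{\sin2\theta}2,\quad\Psi^2=\frac{\sin^2\theta}{\bm},\qquad g_j=\p_\theta\Psi^j.$$
They solve the Stokes system in each half-plane with pressure $2\bm g_j|x|^{-2}$, and their traction on circles is $\bm|x|^{-2}(-4g_je_r+g_j'e_\theta)$. On $\{x_2=0\}\setminus\{0\}$ they are tangent, and both $W^j$ and the shear stress are continuous. A direct computation gives
\begin{equation}
\begin{aligned}
2\bm DU_A:DW^1&=4|x|^{-2}\,(\bm a\cos4\theta-b\sin4\theta),\\
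2\bm DU_A:DW^2&=4|x|^{-2}\,(\bm^{-1}b\cos4\theta+a\sin4\theta).
\end{aligned}
\label{kern}
\end{equation}
Let $\chi$ be smooth and radial, equal to $0$ on $B_{1/4}$ and to $1$ outside $B_{1/2}$. For $r\le\frac12$ define
$$\Phi^j_r=\n^\perp\big(\chi(x/r)\Psi^j\big),\qquad L^j_r(u)=\int_{\R^2}2\bm D\widetilde u:D\Phi^j_r.$$
Here $\widetilde u$ is any compactly supported, divergence free $H^1$ field, tangent to $\{x_2=0\}$ and equal to $u$ on $B_{r/2}$. The choice of $\widetilde u$ is irrelevant, since $\Phi^j_r=W^j$ is a homogeneous solution outside $B_{r/2}$. Put
$$\mathcal A_r(u)=\frac{1}{2\pi(\mu_++\mu_-)}\big(-L^1_r(u),\ \mu_+\mu_-L^2_r(u)\big).$$

\begin{lemme}\label{proj}
We have $\mathcal A_r(e_1)=0$, $\mathcal A_r(U_A)=A$ and $|\mathcal A_r(u)|\le C|\n u|_r$.
\end{lemme}
\begin{proof}
Let $u$ be $e_1$ or $U_A$, and let $\mathbb S$ denote the stress. Integrating by parts inside and outside any large circle gives
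$$L^j_r(u)=\oint\big(W^j\cdot\mathbb S(u)e_r-u\cdot\mathbb S(W^j)e_r\big).$$
For $u=e_1$ this is inversely proportional to the radius of the circle, so it is zero. For $u=U_A$ let $d(\theta)=-a\cos2\theta+\bm^{-1}b\sin2\theta$. Then $u\cdot e_r=|x|d$, and $u\cdot e_\theta=|x|(d'/2+{\rm const})$ in each half-plane. Hence
$$L^j_r(U_A)=\int_0^{2\pi}\bm\big(6g_jd-\tfrac12g_j'd'\big)d\theta=4\int_0^{2\pi}\bm g_jd\,d\theta.$$
This equals $-2\pi(\mu_++\mu_-)a$ for $j=1$, and $2\pi(\mu_+^{-1}+\mu_-^{-1})b$ for $j=2$.

For the bound, subtract from $u_1$ its mean on $B_r$, and obtain $\widetilde u$ by cutting off in $B_r$ the stream function which vanishes on $\Sigma$. Poincar\'e's inequality gives $\|\n\widetilde u\|_{L^2}\le Cr|\n u|_r$, while $\|\n\Phi_r^j\|_{L^2}\le C/r$.
\end{proof}

\section{Estimates for the momentum equation with variable coefficients}\label{s3}
Consider $u\in V$ and $f\in L^2$ such that
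\begin{equation}
\int2\nu Du:D\va=\int f\cdot\va\qquad\mbox{for all }\va\in V.
\label{ell}
\end{equation}
The momentum equation, together with (\ref{BC}), is (\ref{ell}) with $\nu=\mu(\rho)$ and $f=-\rho\dot u$. From now on $|\nu/\bm-1|\le\delta_0$ and $|\rho/\bar\rho-1|\le\frac12$, where $\delta_0$ is a small constant. These conditions are preserved by the mass equation.

\subsection{Elliptic estimates}
\begin{lemme}\label{var}
If $\int f_1=0$, then (\ref{ell}) has a solution, unique up to a multiple of $e_1$. There is a pressure $\Pi$ such that
\begin{equation}
\int2\nu Du:D\va=\int f\cdot\va+\int\Pi\dv\va\quad\mbox{for all }\va\in H,\qquad\|\n u\|_4+\|\Pi\|_4\le C\|f\|_2.
\label{press}
\end{equation}
If $\nu\in W^{1,\infty}(\Omega)$ and $p\in\{2,4\}$, then $\|\n u\|_{W^{1,p}(\Omega)}\le C'\|f\|_p$, where $C'$ also depends on $\|\n\nu\|_{L^\infty(\Omega)}$. If $\nu$ and $f$ are smooth on each closed layer, so is $u$.
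\end{lemme}
\begin{proof}
The constant $e_2$ is orthogonal to $V$, so we may assume that $f=-\dv F_0$ with $\|F_0\|_{W^{1,p}}\le C\|f\|_p$. Then (\ref{ell}) is (\ref{base}) with $F=F_0+2(\bm-\nu)Du$. For $\delta_0$ small, Lemma \ref{stokes} makes this a contraction for the norms $\|\n u\|_p$, $p=2,4$. If $\nu$ is Lipschitz, it is also a contraction for $\|\n u\|_{W^{1,p}(\Omega)}+\lambda\|\n u\|_p$ with $\lambda$ large. The pressure, normalized to have zero mean in each layer, is bounded by Ne\v cas' inequality. Smoothness follows as usual by differentiating in $x_1$, which preserves $V$, and recovering the normal derivatives from the equation.
\end{proof}

\subsection{A bound on the acceleration}
The following estimate does not involve any derivative of the density.

\begin{proposition}\label{hoff}
Assume that $u_0$ solves (\ref{ell}) with $\nu=\mu(\rho_0)$ and $f=f_0$, and that $\e_0=\|u_0\|_2+\|f_0\|_2$ is smaller than a suitable constant. Then a strong solution satisfies $\dot u\in C([0,T];L^2)$ and
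$$\sup_{[0,T]}\big(\|u\|_{W^{1,4}}+\|\dot u\|_2+\|\p_tu\|_2\big)+\|\dot u\|_{L^2_T(L^4)}\le C\e_0,$$
with $C$ independent of $T$.
\end{proposition}
\begin{proof}
The energy equality gives $\|u\|_2\le C\e_0$. Let $Y=\|\dot u\|_2$, so that $\|\n u\|_4+\|\Pi\|_4\le CY$. Since $\Sigma$ is flat, $u\cdot\n\va\in H$ for $\va\in V\cap H^2(\Omega)$. In particular $\dot u\in L^2_T(H)$. For such $\va$, which are dense in $V$, the transport equation for $\nu=\mu(\rho)$ gives
$$\frac d{dt}\int2\nu Du:D\va=\int2\nu D\dot u:D\va+\int2\nu Du:D(u\cdot\n\va)+\int R_0:\n\va,$$
with $|R_0|\le C|\n u|^2$. We apply (\ref{press}) to the test field $u\cdot\n\va$, whose divergence is $\p_iu_j\p_j\va_i$. This yields
\begin{equation}
\frac d{dt}\int\rho\dot u\cdot\va-\int\rho\dot u\cdot(u\cdot\n\va)+\int2\nu D\dot u:D\va=\int R:\n\va,\qquad\|R\|_2\le CY^2.
\label{dotu}
\end{equation}

We next correct the divergence of $\dot u$. For $G\in H^1(\Omega)$ tangent to $\Sigma$, let $w=\mathcal BG$ solve in each layer
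$$-\Delta w+\n\pi=0,\qquad\dv w=\dv G,\qquad w=0\mbox{ on }\Sigma.$$
Then $\|\n w\|_2\le C\|\dv G\|_2$. If $(z,\pi')$ solves the Dirichlet Stokes problem with force $\phi$, then $\int w\cdot\phi=\int\n\pi'\cdot G$. Hence $\|\mathcal BG\|_p\le C\|G\|_p$ for $1<p<\infty$.

Take $w=\mathcal B(u\cdot\n u)$ and $v=\dot u-w\in L^2_T(V)$. Since $\dv(u\cdot\n u)=\p_iu_j\p_ju_i$, we have $\p_tw=2\mathcal B(\p_tu\cdot\n u)$. Subtract $w$ in (\ref{dotu}). The function $\rho v$ then has a time derivative in $L^2_T(V')$, and $\rho$ is Lipschitz in time. The usual regularization in time shows that $v\in C([0,T];L^2)$ and
$$\frac12\frac d{dt}\int\rho|v|^2+\int2\nu|Dv|^2=\int(R-2\nu Dw):\n v-\int\rho(\p_tw+u\cdot\n w)\cdot v.$$
As $w\in C([0,T];L^2)$, the function $Y$ is continuous. As long as $Y+\|u\|_2\le\eta_0\le1$, we have $\|u\|_\infty\le C\eta_0$ and
$$\|\p_tu\|_2\le CY,\qquad\|w\|_2\le C\eta_0Y,\qquad\|\n w\|_2+\|\p_tw+u\cdot\n w\|_{4/3}\le CY^2.$$
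Testing the equation with $e_1$ gives $\int\rho\dot u_1=0$, and $\dot u_2=0$ on $\Sigma$. So Poincar\'e's inequality gives $\|\dot u\|_4\le C(\|\n v\|_2+Y^2)$. For $\eta_0$ small, it follows that $Y$ is comparable to $\|v\|_2$ and that $\|\dot u\|_4+\|v\|_4\le C\|\n v\|_2$. The right-hand side of the energy identity is then at most $C\eta_0\|\n v\|_2^2$. By Korn's inequality,
$$\frac d{dt}\int\rho|v|^2+c\|\n v\|_2^2\le0.$$
At $t=0$ we have $\int\rho_0v\cdot\va=-\int(f_0+\rho_0w)\cdot\va$ for all $\va\in V$, and $\|w(0)\|_2\le C\e_0^2$. Thus $Y(0)+\|v(0)\|_2\le C\e_0$, and a continuity argument ends the proof.
\end{proof}

\subsection{Amplification of the strain by a wedge}
Set
$$q=\sqrt{\mu_+\mu_-},\qquad\tau_\pm=\frac q{\mu_\pm},\qquad\kappa=\frac{2q}{\mu_++\mu_-},\qquad\beta=\frac{|1-2\kappa^2|}{\kappa^2}.$$
Assumption (\ref{hyp}) gives $\frac13<\kappa^2<1$, that is $\beta<1$. Fix $\beta<\beta_1<\beta_2<1$. On the closed layer $\overline{\Omega}_\pm$, near $0$, define the linear functions
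$$\Lambda_s(x)=\pm x_1-e^s\tau_\pm|x_2|.$$
If $A=(a,qae^y)$ with $a>0$, then
\begin{equation}
U_A\cdot\n\Lambda_s=-a\Lambda_s-2a\tau_\pm(e^s-e^y)|x_2|.
\label{drift}
\end{equation}
Thus $\{\Lambda_y=0\}$ consists of the two outgoing rays of $U_A$.

We write $\nu=\bm(1-\delta m)$, with $\delta$ small. Given $\omega\in(0,1)$, we say that $m$ is an {\it $\ell$-front} if $-\delta\le m\le1+\delta$ everywhere and, in $B_{1/2}$,
$$m\ge1-\delta\ \mbox{ where }\Lambda_\omega>2\ell,\qquad m\le\delta\ \mbox{ where }\Lambda_{-\omega}<-2\ell.$$
No regularity is required in the transition zone. For a solution of (\ref{ell}) and $N\ge1$ put
$$r_k=\tfrac12e^{-Nk},\qquad A_k=(a_k,b_k)=\mathcal A_{r_k}(u),\qquad E_k=|\n(u-U_{A_k})|_{r_k},\qquad\mathcal F=\|f\|_{L^2(B_{1/2})}.$$
Given $M$, we call the index $k$ {\it good} if
$$a_k>0,\qquad b_k=qa_ke^{y_k}\mbox{ with }|y_k|\le\beta_2\omega,\qquad E_k\le M\delta a_k,\qquad\mathcal F\le\delta^2a_k.$$

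\begin{proposition}\label{amp}
There are $\omega$ and $N$ such that the following holds for every large enough $M$, and then every small enough $\delta$. Let $\gamma=\kappa\delta/(2\pi)$.
\begin{enumerate}
\item If $|m|\le2$, then for every $k\ge0$,
\begin{equation}
E_{k+1}\le\tfrac12E_k+C_N(\delta|A_k|+\mathcal F).
\label{exc}
\end{equation}
\item If $m$ is an $\ell$-front, $r_{k+1}\ge\ell$ and $k$ is good, then $k+1$ is good and
$$a_{k+1}\ge e^{\gamma N}a_k,\qquad|y_{k+1}|\le\max(|y_k|,\beta_1\omega).$$
\end{enumerate}
\end{proposition}
\begin{proof}
We rewrite (\ref{ell}) as
\begin{equation}
\int2\bm Du:D\va=\delta\int2\bm m\,Du:D\va+\int f\cdot\va.
\label{pert}
\end{equation}

{\it Step 1: the excess.} In $B_{r_k}$ write $f=-\dv F_0$ with $|F_0|_{r_k}\le C\mathcal F$, by solving a Dirichlet problem for the Laplacian. The tensor $F=(F_0+2\delta\bm mDu)1_{B_{r_k}}$ satisfies
$$|F|_{r_k}\le C\big(\delta|A_k|+\delta E_k+\mathcal F\big).$$
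Let $v$ solve (\ref{base}) with this source. By Lemma \ref{stokes}, $|\n v|_{r_k}\le C|F|_{r_k}$. The field $h=u-U_{A_k}-v$ is a homogeneous solution in $B_{r_k}$. By Lemma \ref{stokes} again, there is $A$ with $|\n(h-U_A)|_{r_{k+1}}\le Ce^{-N}|\n h|_{r_k}$. Lemma \ref{proj} now gives
$$E_{k+1}\le C|\n(u-U_{A_k+A})|_{r_{k+1}}\le Ce^{-N}E_k+Ce^{N/2}|F|_{r_k}.$$
This is (\ref{exc}) for $N$ large and $\delta$ small.

{\it Step 2: the increment of $A_k$.} Assume the hypotheses of the second statement. The field $\va=\Phi^j_{r_{k+1}}-\Phi^j_{r_k}$ belongs to $V$ and is supported in $B_{r_k/2}$. With this test field, the left-hand side of (\ref{pert}) is $L^j_{r_{k+1}}(u)-L^j_{r_k}(u)$.

On the right-hand side, we drop $f$ and replace $Du$ by $DU_{A_k}$. This costs $C_N(\mathcal F+\delta E_k)\le C_{N,M}\delta^2a_k$. We then replace $D\va$ by $DW^j1_{\mathcal C}$, where $\mathcal C=\{r_{k+1}<|x|<r_k\}$. The difference is $O(|x|^{-2})$ and is supported in the two annuli $r_i/4\le|x|\le r_i$, $i=k,k+1$. So this costs $C\delta a_k$, with $C$ independent of $N$. Put
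$$\sigma=\frac{2\delta N}\pi,\qquad\langle G\rangle=\frac1N\int_{\mathcal C}m\,G\,\frac{dx}{|x|^2},\qquad y=y_k,$$
and let $\mathcal E$ denote any quantity bounded by $C/N+C_{N,M}\delta$. From (\ref{kern}) we get
$$\begin{aligned}
\log\frac{a_{k+1}}{a_k}&=\sigma\Big\langle\frac\kappa2e^{y}\sin4\theta-\frac{\bm}{\mu_++\mu_-}\cos4\theta\Big\rangle+\sigma\mathcal E,\\
\log\frac{b_{k+1}}{b_k}&=\sigma\Big\langle\frac\kappa2e^{-y}\sin4\theta+\frac{q^2/\bm}{\mu_++\mu_-}\cos4\theta\Big\rangle+\sigma\mathcal E.
\end{aligned}$$
Since $\bm+q^2/\bm=\mu_++\mu_-$, subtracting gives
\begin{equation}
y_{k+1}-y_k=\sigma\big\langle\cos4\theta-\kappa\sinh y\,\sin4\theta\big\rangle+\sigma\mathcal E.
\label{dy}
\end{equation}

{\it Step 3: the angular averages.} The set $\Gamma=\{\Lambda_0>0\}$ is the union of the sectors $0<\theta<\phi_+$ and $\pi<\theta<\pi+\phi_-$, where $\cot\phi_\pm=\tau_\pm$. We have
$$\sin2\phi_\pm=\kappa,\qquad\cos2\phi_\pm=\frac{\mu_\mp-\mu_\pm}{\mu_++\mu_-},$$
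and therefore
\begin{equation}
\int_0^{\phi_\pm}\sin4\theta\,d\theta=\frac{\kappa^2}2,\qquad\int_0^{\phi_\pm}\cos4\theta\,d\theta=\frac\kappa2\,\frac{\mu_\mp-\mu_\pm}{\mu_++\mu_-}.
\label{ang}
\end{equation}
The strips $\{0<\Lambda_\omega\le2\ell\}$ and $\{-2\ell\le\Lambda_{-\omega}<0\}$ meet $\mathcal C$ in a set of measure at most $C\ell/r_{k+1}\le C$ for $|x|^{-2}dx$. So, up to errors $\mathcal E$, we may assume that $0\le m\le1$ and that $m=1_\Gamma$ outside the two thin cones $\{\Lambda_\omega\le0\le\Lambda_{-\omega}\}$. Their opening is $O(\omega)$, and (\ref{ang}) gives
$$\log\frac{a_{k+1}}{a_k}=\sigma\Big(\frac{\kappa^3}2+\frac\kappa2\,\frac{(\mu_+-\mu_-)^2}{(\mu_++\mu_-)^2}+O(\omega)+\mathcal E\Big)=\sigma\Big(\frac\kappa2+O(\omega)+\mathcal E\Big),$$
as well as $\langle\sin4\theta\rangle=\kappa^2+O(\omega)+\mathcal E$.

We need more precision on $\langle\cos4\theta\rangle$. By (\ref{ang}), the contributions of the two sectors of $\Gamma$ cancel. The boundary of $\Gamma$ cuts each thin cone into two sectors of opening $\kappa\omega/2+O(\omega^2)$. The function $m-1_\Gamma$ takes its values in $[-1,0]$ on one of them and in $[0,1]$ on the other. On both, $\cos4\theta=1-2\kappa^2+O(\omega)$. Adding the two layers, we find
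$$|\langle\cos4\theta\rangle|\le\kappa|1-2\kappa^2|\,\omega+C\omega^2+|\mathcal E|=\kappa^3\beta\omega+C\omega^2+|\mathcal E|.$$
Thus (\ref{dy}) becomes
$$y_{k+1}=(1-\sigma\kappa^3)y_k+\sigma\kappa^3\vartheta_k,\qquad|\vartheta_k|\le\beta\omega+C\omega^2+C|\mathcal E|.$$

{\it Step 4: choice of the constants.} Take $\omega$ small, then $N$ large, then any $M$ large compared with the constant $C_N$ of (\ref{exc}), and finally $\delta$ small. We obtain $\sigma\kappa^3<1$, $|\vartheta_k|\le\beta_1\omega$ and $\log(a_{k+1}/a_k)\ge\sigma\kappa/4=\gamma N$. This proves the two inequalities of the second statement. Finally (\ref{exc}) gives $E_{k+1}\le(M/2+CC_N)\delta a_k\le M\delta a_{k+1}$, so $k+1$ is good.
\end{proof}

\section{The mass conservation equation}\label{s4}
We fix $\omega,N,M,\delta$ as in Proposition \ref{amp}. Below we may increase $M$ in terms of $N$, and then decrease $\delta$. We also fix $\e>0$, small enough for Proposition \ref{hoff} to apply. The last parameter to be chosen is the initial thickness $\ell_0$.

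\subsection{The initial data}
Let $\zeta$ be a smooth radial cut-off with values in $[0,1]$, equal to $1$ on $B_1$ and supported in $B_2$. Let $\Theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-\frac12]$ and to $1$ on $[\frac12,\infty)$. Since $\mu'(\rho_\pm)\neq0$, we can define $\rho_0^*$ by
$$\mu(\rho_0^*)=\bm(1-\delta m^*),\qquad m^*=\zeta\,\Theta(\Lambda_0/\ell_0),\qquad\|\rho_0^*-\bar\rho\|_\infty\le C\delta.$$
This density is smooth on each closed layer, and $m^*$ is an $\ell_0$-front.

The field $\bar u=\n^\perp\big(\zeta(-x_1x_2+qx_2^2/\bm)\big)$ belongs to $V$ and equals $U_{(1,q)}$ on $B_1$. Its shear stress $\bm\p_2\bar u_1$ equals $2q\zeta$ on both sides of $\{x_2=0\}$. So it solves (\ref{ell}) with $\nu=\bm$ and with $f=\bar f:=-\bm\Delta\bar u$, computed in each layer. Note that $\bar f=0$ on $B_1$.

Let $u_0^*$ be the solution with zero mean of (\ref{ell}) for $\nu=\mu(\rho_0^*)$ and $f=\e\bar f$. By Lemmas \ref{stokes} and \ref{var}, it is smooth on each closed layer, $(\rho_0^*,u_0^*)\in\mathcal D$, and
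$$\|\n(u_0^*-\e\bar u)\|_4\le C\delta\e.$$
Denote by $A_k^*$ the linear parts of $u_0^*$. We have $\mathcal F=0$, $A_0^*=\e(1,q)+O(\delta\e)$ and $E_0\le C\delta\e$. So the index $0$ is good, with $|y_0^*|\le\beta_1\omega$. By Proposition \ref{amp}, as long as $r_k\ge\ell_0$, the sequence $a_k^*$ increases and
\begin{equation}
a_k^*\ge\tfrac\e2e^{\gamma Nk},\qquad|y_k^*|\le\beta_1\omega.
\label{init}
\end{equation}

Let $t_1>0$ be a small time, to be fixed below independently of $\ell_0$. We define $\mathcal U$ as the set of data in $\mathcal D$ such that, writing $\mu(\rho_0)=\bm(1-\delta m_0)$,
$$\|\rho_0-\rho_0^*\|_\infty<\delta,\quad\|m_0-m^*\|_\infty<\delta,\quad\|u_0-u_0^*\|_2<\e t_1,\quad\|f_0-\e\bar f\|_2<\e.$$
Here $f_0=\e\bar f-\dv\big(2\mu(\rho_0)Du_0-2\mu(\rho_0^*)Du_0^*\big)$ in $\Omega$. The set $\mathcal U$ is an open neighborhood of $(\rho_0^*,u_0^*)$ in $\mathcal D$, and $u_0$ solves (\ref{ell}) with $f=f_0$. By Proposition \ref{hoff}, the corresponding strong solutions satisfy
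\begin{equation}
\|u\|_{W^{1,4}}+\|u\|_\infty+\|\rho\dot u\|_2+\|\p_tu\|_2\le C\e,
\label{unif}
\end{equation}
uniformly in $\ell_0$ and in time.

\subsection{Collapse of the front}
Let $X(t,\xi)$ be the flow of $u$. It preserves $\Sigma$ and each layer. Put
$$z(t)=X(t,0)\in\Sigma,\qquad Z(t,\xi)=X(t,\xi)-z(t).$$
The function $m$ defined by $\mu(\rho)=\bm(1-\delta m)$ is transported by $X$.

\begin{proposition}\label{front}
There is $c_1>0$, independent of $\ell_0$, such that the following holds for $\ell_0$ small enough. Define
$$\ell(t)=(\ell_0^\gamma-c_1\gamma\e t)^{1/\gamma},\qquad T_0=\frac{\ell_0^\gamma}{c_1\gamma\e}.$$
For data in $\mathcal U$, for $t<\min(T_0,T^*)$ and for $\xi\in\overline B_1\cap\overline\Omega_\pm$,
\begin{equation}
\begin{aligned}
\Lambda_0(\xi)\le\ell_0/2&\ \Longrightarrow\ \Lambda_\omega(Z(t,\xi))<\ell(t),\\
\Lambda_0(\xi)\ge-\ell_0/2&\ \Longrightarrow\ \Lambda_{-\omega}(Z(t,\xi))>-\ell(t).
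\end{aligned}
\label{trap}
\end{equation}
\end{proposition}
\begin{proof}
At time $t$ we apply the notation of Proposition \ref{amp} to $u(t,z(t)+\cdot)$, with $f=-\rho\dot u$.

{\it Step 1: one index stays good.} By (\ref{unif}), $E_0+\mathcal F\le C_0\e$ for some constant $C_0$. Fix $K$ with $\delta^2e^{\gamma NK}\ge4C_0$, and take $\ell_0\le r_K$. Each $\mathcal A_{r_k}$ is linear and continuous on $V$. Linear forms which are continuous on $L^2$ are dense in $V'$, so there is $C_K$, depending on $K$, $N$ and $\delta$, such that
$$|\mathcal A_{r_k}(v)|\le\delta^2\|v\|_{H^1}+C_K\|v\|_2\qquad(v\in V,\ k\le K).$$
For $t\le t_1$, the field $u(t,z(t)+\cdot)-u_0^*$ is $O(\e)$ in $H^1$ and $O(\e t_1)$ in $L^2$, by (\ref{unif}). Hence, for $t_1$ small independently of $\ell_0$,
$$|A_k-A_k^*|\le\delta\e\qquad(k\le K,\ t\le t_1).$$
Together with (\ref{init}), this gives
$$a_K\ge\tfrac\e4e^{\gamma NK},\qquad|y_K|\le\beta_2\omega,\qquad E_0+\mathcal F\le\delta^2a_K,\qquad|A_k|\le Ca_K\quad(k\le K).$$
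Iterating (\ref{exc}), we find $E_K\le CC_N\delta a_K\le M\delta a_K$. So $K$ is good for all $t\le t_1$. We take $\ell_0$ so small that $T_0\le t_1$.

{\it Step 2: the first contact.} The implications (\ref{trap}) hold at $t=0$, because $\Lambda_\omega\le\Lambda_0\le\Lambda_{-\omega}$. If they fail later, there is by compactness a first time $t$ at which one of the inequalities becomes an equality, at some point $x=Z(t,\xi)$. Write $\ell=\ell(t)$.

At that time both inequalities still hold in the weak sense. Since $|Z(t,\xi)-\xi|\le C\e t_1$, every point of $B_{3/4}$ comes from $B_1$, if $t_1$ is small. Consequently, in $B_{3/4}$,
\begin{equation}
m(t,z(t)+\cdot)\ge1-\delta\ \mbox{ where }\Lambda_\omega>\ell,\qquad m(t,z(t)+\cdot)\le\delta\ \mbox{ where }\Lambda_{-\omega}<-\ell.
\label{pattern}
\end{equation}
In particular $m(t,z(t)+\cdot)$ is an $\ell$-front. By Step 1 and Proposition \ref{amp}, every $k\ge K$ with $r_k\ge\ell$ is good, and
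\begin{equation}
a_k\ge c\,\e\,r_k^{-\gamma}.
\label{lower}
\end{equation}
Suppose that $\Lambda_\omega(x)=\ell$. The case $\Lambda_{-\omega}(x)=-\ell$ is the same with all signs reversed. In both cases $|x|$ is comparable to $\ell+|x_2|$.

If $|x|\ge r_K$, then $\Lambda_0(x)=\ell+(e^\omega-1)\tau_\pm|x_2|\ge c\,\omega r_K$. On the other hand, $\Lambda_0(x)\le\Lambda_0(\xi)+C\e t\le\ell_0+C\e T_0$. This is impossible for $\ell_0$ small.

If $|x|<r_K$, let $k\ge K$ be the largest index with $r_k\ge\max(|x|,\ell)$. Then $r_k\le C_N(\ell+|x_2|)$. By Morrey's inequality,
$$|\p_tZ(t,\xi)-U_{A_k}(x)|\le Cr_kE_k\le CM\delta a_kr_k.$$
Since $|y_k|\le\beta_2\omega$, identity (\ref{drift}) gives
$$\frac d{dt}\Lambda_\omega(Z(t,\xi))\le-c\,\omega a_k(\ell+|x_2|)+CM\delta a_kr_k\le-c_{\omega,N}\,a_kr_k,$$
provided $\delta$ is small. By (\ref{lower}) and $r_k\ge\ell$, the right-hand side is at most $-2c_1\e\ell^{1-\gamma}$, for some $c_1>0$ independent of $\ell_0$. With this choice of $c_1$ we have $\ell'=-c_1\e\ell^{1-\gamma}$. So $\Lambda_\omega(Z(\cdot,\xi))-\ell$ has a negative derivative at the time when it first reaches $0$ from below. This is a contradiction.
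\end{proof}

\section{Proof of theorem \ref{th1}}\label{s5}
We choose $\delta$ and $\e$ small in terms of $\eta$, and $\ell_0$ so small that $T_0\le T$. Existence and uniqueness of a maximal strong solution are given by Proposition \ref{local} in the appendix. The bounds by $\eta$ follow from (\ref{unif}) and from the mass equation.

Suppose that $T^*>T_0$. Then $\n u\in L^1(0,T_0;L^\infty)$, so $X(T_0,\cdot)$ is injective. But the point $\xi=(\ell_0/2,0)$ satisfies both premises of (\ref{trap}). Hence
$$|X(t,\xi)-X(t,0)|<\ell(t)\longrightarrow0\qquad\mbox{as }t\to T_0,$$
which is a contradiction. Therefore $T^*\le T_0$.

If $\int_0^{T^*}\|\n u\|_\infty dt$ were finite, $\n\rho$ would stay bounded in $L^\infty(\Omega)$. By Lemma \ref{var} and (\ref{unif}), $u$ would stay bounded in $H^2(\Omega)$. Proposition \ref{local} would then extend the solution beyond $T^*$. So this integral is infinite.

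Finally, suppose that $\rho$ stays bounded in $C^\alpha(\Omega)$. We apply Lemma \ref{stokes} with $X=C^\alpha(\Omega)$, as in the proof of Lemma \ref{var}, and use $W^{1,4}\subset C^\alpha$:
$$\|\n u\|_{C^\alpha(\Omega)}\le C_\alpha\big(\delta\|\n u\|_{C^\alpha(\Omega)}+\|\mu(\rho)\|_{C^\alpha(\Omega)}\|\n u\|_\infty+\|\dot u\|_4\big).$$
The first term on the right is absorbed if $\delta$ has been chosen small in terms of $\alpha$. The second is absorbed by interpolating $L^\infty$ between $C^\alpha$ and $L^4$. By Proposition \ref{hoff} we obtain $\n u\in L^2(0,T^*;L^\infty)$, which we have just excluded. \hfill$\Box$

\section{Proof of theorem \ref{th2}}\label{s6}
Let $J_n$ act in each layer by even reflection across $\Sigma$, followed by convolution with a nonnegative mollifier supported in $B_{1/n}$. In (\ref{NS}) and (\ref{BC}) we replace $\mu(\rho)$ by $\nu_n=J_n\mu(\rho)$. We keep $\rho_0$, and we replace $u_0$ by the solution $u_0^n$ of (\ref{ell}) with coefficient $\nu_n(0)$, with the same force $f_0$ and the same mean. Then $u_0^n\to u_0$ in $W^{1,4}$.

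\subsubsection*{Uniform bounds}
The proof of Proposition \ref{local} applies to this system without change. The reflected velocity is divergence free and belongs to $W^{1,4}$. So Friedrichs' commutator estimate gives
$$\|(\p_t+u^n\cdot\n)\nu_n\|_4\le C\|\n u^n\|_4.$$
In (\ref{dotu}) this only adds to $R$ a term of size $CY^2$ in $L^2$. Hence Proposition \ref{hoff} and (\ref{unif}) hold uniformly in $n$. For fixed $n$, the coefficient $\nu_n$ is Lipschitz in each layer, uniformly in time. Lemma \ref{var} then gives $\n u^n\in L^2(\R^+;L^\infty)$, and the solution $(\rho^n,u^n)$ is global.

If $m$ satisfies (\ref{pattern}) and $\ell\ge C/n$, then the translate of $J_nm$ is an $\ell$-front. So the proof of Proposition \ref{front} applies, for $n$ large, as long as $\ell(t)\ge C/n$. In particular, for each $t<T_0$, property (\ref{pattern}) holds for all large $n$, with the center $z^n(t)$.

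\subsubsection*{Compactness arguments}
By (\ref{unif}) and Ascoli's theorem, along a subsequence $u^n\to u$ and $z^n\to z$ locally uniformly. Also $\n u^n$ and $\p_tu^n$ converge weakly. By the stability theorem of DiPerna and Lions \cite{DL}, $\rho^n\to\rho$ in $C([0,t];L^p)$ for all finite $t$ and $p$. Thus $(\rho,u)$ is a global weak solution with the stated regularity. It coincides with the strong solution on $[0,T^*)$, by the uniqueness part of Proposition \ref{local}.

Property (\ref{pattern}) passes to the limit almost everywhere, for each $t<T_0$. Since $\rho\in C(\R^+;L^2)$, it also holds at $t=T_0$ with $\ell=0$. So each layer contains two open sectors with vertex $z(T_0)$, on which $m\ge1-\delta$ and $m\le\delta$ respectively. This is the claimed discontinuity. \hfill$\Box$

\section{Appendix}
We adapt the usual construction of strong solutions (see \cite{CK}) to the conditions (\ref{BC}).

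\begin{proposition}\label{local}
Let $(\rho_0,u_0)\in\mathcal D$ satisfy $|\mu(\rho_0)/\bm-1|\le\delta_0$ and $|\rho_0/\bar\rho-1|\le\frac12$. There is a strong solution on a time interval whose length depends only on a bound for $\|\rho_0\|_{W^{1,\infty}(\Omega)}+\|u_0\|_{H^2(\Omega)}$. It is unique among weak solutions with density bounded above and below, $u\in L^\infty_T(V\cap W^{1,4})$ and $\p_tu\in L^\infty_T(L^2)$.
\end{proposition}
\begin{proof}
In this proof $C_*$ denotes constants which depend on that bound. Consider the set of $V$-valued fields $v$ with $v(0)=u_0$ and
$$\|v\|_{L^\infty_T(H^2(\Omega))}+\|v\|_{L^2_T(W^{2,4}(\Omega))}+\|\p_tv\|_{L^\infty_T(L^2)}+\|\p_tv\|_{L^2_T(H^1)}\le R.$$
For $R$ large it is not empty: it contains the solution of the linear problem below with $\rho=\rho_0$ and $G=0$. Let $\rho$ be transported by $v$, and let $G=-\rho\,v\cdot\n v$. For $T$ small in terms of $R$, the field $v$ stays close to $u_0$ in $W^{1,4}$, and
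$$\|\n\rho\|_{L^\infty(\Omega)}+\|G\|_4\le C_*,\qquad\|\p_t\rho\|_\infty+\|\p_tG\|_{V'}\le C_R.$$
For the last bound, integrate the term $\rho\,v\cdot\n\p_tv$ by parts in each layer. We solve
$$\int\rho\,\p_tu\cdot\va+\int2\mu(\rho)Du:D\va=\int G\cdot\va\quad(\va\in V),\qquad u(0)=u_0,$$
by Galerkin's method, in spaces which contain $u_0$. Since $u_0$ satisfies (\ref{BC}), we have $\|\p_tu(0)\|_2\le C_*$. Differentiating in time and testing with $\p_tu$ gives, for $T$ small,
$$\|\p_tu\|_{L^\infty_T(L^2)}+\|\p_tu\|_{L^2_T(H^1)}\le C_*.$$
Lemma \ref{var} then bounds $u$ by $C_*$ in $L^\infty_T(H^2(\Omega))\cap L^2_T(W^{2,4}(\Omega))$. So $v\mapsto u$ preserves our set, if $R$ is large and then $T$ is small.

For two fields $v,v'$ of this set, the mass equation gives
$$\|\rho-\rho'\|_{L^\infty_T(L^4)}\le C_*T^{1/2}\|v-v'\|_{L^2_T(H^1)}.$$
The source term in the equation for $u-u'$ is bounded in $V'$ by $C_R(\|\rho-\rho'\|_4+\|v-v'\|_2)$. Hence the map is a contraction in $L^\infty_T(L^2)\cap L^2_T(H^1)$ for $T$ small. Its fixed point is a strong solution.

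Now let $(\rho',u')$ be a weak solution as in the statement, with the same data. The differences $\widetilde\rho=\rho'-\rho$ and $\widetilde u=u'-u$ satisfy
$$\begin{aligned}
(\p_t+u'\cdot\n)\widetilde\rho&=-\widetilde u\cdot\n\rho,\\
\rho'(\p_t+u'\cdot\n)\widetilde u-\dv(2\mu(\rho')D\widetilde u)&=-\widetilde\rho\,\dot u-\rho'\widetilde u\cdot\n u+\dv\big(2(\mu(\rho')-\mu(\rho))Du\big),
\end{aligned}$$
the second equation being understood in $V'$. We estimate $\widetilde\rho$ in $L^4$, which is legitimate by \cite{DL}, and we test the second equation with $\widetilde u$. After absorbing $\|\n\widetilde u\|_2$, we get
$$\frac d{dt}\big(\|\widetilde\rho\|_4^2+\|\sqrt{\rho'}\,\widetilde u\|_2^2\big)\le C'\big(\|\widetilde\rho\|_4^2+\|\sqrt{\rho'}\,\widetilde u\|_2^2\big),$$
where $C'$ depends on the strong solution and on the bounds for $\rho'$. Gr\"onwall's lemma gives uniqueness.
\end{proof}

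\begin{thebibliography}{99}
\bibitem{AZ} H. ABIDI and P. ZHANG. On the global well-posedness of 2-D density-dependent Navier-Stokes system with variable viscosity. arXiv:1301.2371.
\bibitem{ADN} S. AGMON, A. DOUGLIS and L. NIRENBERG. Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II. \textit{Comm. Pure Appl. Math.} 17 (1964).
\bibitem{Bo} D. B. BOGY. Two edge-bonded elastic wedges of different materials and wedge angles under surface tractions. \textit{J. Appl. Mech.} 38 (1971).
\bibitem{CC} A. CASTRO, D. C\'ORDOBA, C. FEFFERMAN, F. GANCEDO and J. G\'OMEZ-SERRANO. Splash singularities for the free boundary Navier-Stokes equations. \textit{Ann. PDE} 5 (2019).
\bibitem{CK} Y. CHO and H. KIM. Unique solvability for the density-dependent Navier-Stokes equations. \textit{Nonlinear Anal.} 59 (2004).
\bibitem{De} B. DESJARDINS. Regularity results for two-dimensional flows of multiphase viscous fluids. \textit{Arch. Rational Mech. Anal.} 137 (1997).
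\bibitem{DL} R. J. DIPERNA and P.-L. LIONS. Ordinary differential equations, transport theory and Sobolev spaces. \textit{Invent. Math.} 98 (1989).
\bibitem{El} T. M. ELGINDI. Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$. \textit{Ann. of Math.} 194 (2021).
\bibitem{Eu} Finite-time blow-up of smooth solutions to the two-dimensional inhomogeneous incompressible Euler equations. Preprint, arXiv:2612.20340.
\bibitem{Ga} G. P. GALDI. \textit{An introduction to the mathematical theory of the Navier-Stokes equations}. Second edition, Springer, 2011.
\bibitem{GG} F. GANCEDO and E. GARC\'IA-JU\'AREZ. Global regularity of 2D Navier-Stokes free boundary with small viscosity contrast. \textit{Ann. Inst. H. Poincar\'e C} 40 (2023).
\bibitem{GM} M. GIAQUINTA and G. MODICA. Non linear systems of the type of the stationary Navier-Stokes system. \textit{J. Reine Angew. Math.} 330 (1982).
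\bibitem{HSWZ} T. HAO, F. SHAO, D. WEI and Z. ZHANG. Global well-posedness of inhomogeneous Navier-Stokes equations with bounded density. arXiv:2406.19907.
\bibitem{Ha} B. HASPOT. Local well-posedness results for density-dependent incompressible fluids. arXiv preprint, February 2009.
\bibitem{Ho} D. HOFF. Global solutions of the Navier-Stokes equations for multidimensional compressible flow with discontinuous initial data. \textit{J. Differential Equations} 120 (1995).
\bibitem{HN} R. HU, Q.-H. NGUYEN, F. SHAO, D. WEI, P. ZHANG and Z. ZHANG. Solutions of the 3D inhomogeneous incompressible Navier-Stokes system with initial velocity in $VMO^{-1}$. arXiv:2606.20207.
\bibitem{HW} X. HUANG and Y. WANG. Global strong solution with vacuum to the two dimensional density-dependent Navier-Stokes system. \textit{SIAM J. Math. Anal.} 46 (2014).
\bibitem{KRYZ} A. KISELEV, L. RYZHIK, Y. YAO and A. ZLATO\v S. Finite time singularity for the modified SQG patch equation. \textit{Ann. of Math.} 184 (2016).
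\bibitem{KS} A. KISELEV and V. \v SVER\'AK. Small scale creation for solutions of the incompressible two-dimensional Euler equation. \textit{Ann. of Math.} 180 (2014).
\bibitem{LS} O. LADYZHENSKAYA and V. SOLONNIKOV. The unique solvability of an initial-boundary value problem for viscous incompressible inhomogeneous fluids. \textit{J. Soviet Math.} 9 (1978).
\bibitem{Le} L. G. LEAL. \textit{Advanced transport phenomena}. Cambridge University Press, 2007.
\bibitem{LZ} X. LIAO and R. ZIMMERMANN. Global-in-time well-posedness for the two-dimensional incompressible Navier-Stokes equations with freely transported viscosity coefficient. arXiv:2409.06517.
\bibitem{Li} P.-L. LIONS. \textit{Mathematical topics in fluid mechanics, Vol. 1}. Oxford University Press, 1996.
\bibitem{MM} V. MAZ'YA and R. McOWEN. Differentiability of solutions to second-order elliptic equations via dynamical systems. \textit{J. Differential Equations} 250 (2011).
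\bibitem{PZ} M. PAICU and P. ZHANG. Striated regularity of 2-D inhomogeneous incompressible Navier-Stokes system with variable viscosity. \textit{Comm. Math. Phys.} 376 (2020).
\bibitem{PW} Y. PENG and H. WANG. On regularity and stability results of global weak solutions to two-dimensional Navier-Stokes equations with density-dependent viscosity and vacuum. arXiv:2611.12759.
\bibitem{SS} V. A. SOLONNIKOV and V. E. \v S\v CADILOV. On a boundary value problem for a stationary system of Navier-Stokes equations. \textit{Proc. Steklov Inst. Math.} 125 (1973).
\bibitem{YZZ} B. YUAN, R. ZHANG and P. ZHOU. Global well-posedness of strong solutions to the Cauchy problem of 2D nonhomogeneous Navier-Stokes equations with density-dependent viscosity and vacuum. arXiv:2601.22877.
\end{thebibliography}
\end{document}
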